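\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\kb}[2]{|#1\rangle\langle#2|}
\DeclareMathOperator{\Ch}{Ch}
\title{Ferromagnetism in the Hofstadter--Hubbard Model\\ at Every Repulsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the nearest-neighbor Hubbard model on the square lattice, in a uniform orbital magnetic field, has infinitely many ferromagnetic phases for almost every flux $\alpha$ and every repulsion $U>0$. They are incompressible, have density $\norm{q\alpha}$ and Chern number $\pm q$, and their ground states are exactly the mixtures of fully polarized Fermi seas. At rational flux, full polarization is impossible for small $U$. The proof has two parts. A commutator estimate shows that a sufficiently narrow lowest band is ferromagnetic, without using a localized Wannier basis. Self-duality of the critical almost Mathieu operator then produces such bands near every rational $p/q$, with constants independent of $q$.
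\end{abstract}

\section{Introduction}
\label{sec:intro}
We study spin-$\frac12$ electrons on $\Z^2$ with flux $2\pi\alpha$ per plaquette, on-site repulsion $U>0$, and chemical potential $\mu$. The Hofstadter--Hubbard Hamiltonian is
\begin{align}
 \mathbf H=\sum_{x,y,\sigma}H(x,y)\,c^*_{x\sigma}c_{y\sigma}
 +U\sum_x n_{x\uparrow}n_{x\downarrow}-\mu\sum_{x,\sigma}n_{x\sigma},
 \qquad n_{x\sigma}=c^*_{x\sigma}c_{x\sigma}.
 \label{eq:hubbard}
\end{align}
It has no Zeeman term, so it is invariant under spin rotations. The hopping matrix is Harper's operator $H=-(S_1+S_1^*+S_2+S_2^*)$ on $\ell^2(\Z^2)$, where
\begin{align}
 (S_1f)(x)=f(x_1+1,x_2),\qquad (S_2f)(x)=e^{2\pi\ii\alpha x_1}f(x_1,x_2+1).
\end{align}
Let $\Sigma$ be its spectrum and $E_0=\min\Sigma$. Unless stated otherwise, $\alpha$ is any real number. For real $s$, we write $\norm{s}$ for the distance to $\Z$.

Fourier transformation in $x_2$ turns $H$ into the family of critical almost Mathieu operators
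\begin{align}
 (h_\theta\psi)_n=-\psi_{n+1}-\psi_{n-1}-2\cos\bigl(2\pi(\theta+n\alpha)\bigr)\psi_n,
 \qquad \theta\in\mathbb R/\Z.
\end{align}
On each fiber, $S_1$ is the shift and $S_2$ multiplies by $e^{2\pi\ii(\theta+n\alpha)}$. Aubry duality is implemented by the quarter-turn $(\mathcal Rf)(x)=e^{-2\pi\ii\alpha x_1x_2}f(x_2,-x_1)$, for which
\begin{align}
 \mathcal RS_1\mathcal R^*=S_2,\qquad \mathcal RS_2\mathcal R^*=S_1^*,\qquad
 \mathcal RH\mathcal R^*=H,\qquad \mathcal RX_1\mathcal R^*=X_2.
 \label{eq:turn}
\end{align}
Here $X_1,X_2$ are the position operators. We put $\partial_jA=\ii[X_j,A]$.

Both $S_j$ commute with the \emph{magnetic translations}, which send $f$ to $e^{2\pi\ii\alpha x_2}f(x_1+1,x_2)$ and to $f(x_1,x_2+1)$. Let $(e_x)$ be the standard basis. On operators commuting with these translations, $\tau(A)=\langle e_0,Ae_0\rangle$ is a trace, and $|A(x,y)|$ depends only on $y-x$. If $L\geq3$ and $L\alpha\in\Z$, then $\mathbf H$, $H$, $\mathcal R$, $\tau$ and the translations are also defined on the torus $\Lambda_L=(\Z/L\Z)^2$.

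\subsection{Fermi seas and ground states}
Write $N(E)=\tau(\mathbf 1_{(-\infty,E]}(H))$ for the integrated density of states and $\nu$ for the associated measure. When $E$ lies in a gap of $\Sigma$, the operator $P=\mathbf 1_{(-\infty,E]}(H)$ is the \emph{Fermi projector} of that gap.

\begin{theorem}[Gap labeling \cite{TKNN,BES,PSB}]
\label{thm:label}
For every Fermi projector, the Chern number $\Ch(P)=\pm2\pi\ii\,\tau(P[\partial_1P,\partial_2P])$ is an integer, and $\tau(P)-\alpha\Ch(P)\in\Z$. The sign is fixed by the orientation.
\end{theorem}

Let $c^*_\sigma(f)=\sum_xf(x)c^*_{x\sigma}$. A state $\omega$ of the fermion algebra is \emph{invariant} if the magnetic translations preserve it. Its spin-summed density matrix $\gamma$ is defined by
\begin{align}
 \langle f',\gamma f\rangle=\sum_\sigma\omega\bigl(c^*_\sigma(f)c_\sigma(f')\bigr),\qquad 0\leq\gamma\leq2.
\end{align}

\begin{definition}[Ground states and polarized Fermi seas]
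A \emph{ground state} on $\Z^2$ is an invariant state that minimizes the energy per site
\begin{align}
 \mathfrak e(\omega)=\tau\bigl((H-\mu)\gamma\bigr)+U\omega(n_{0\uparrow}n_{0\downarrow}).
\end{align}
For a Fermi projector $P$ and a unit vector $\xi\in\mathbb C^2$, the \emph{polarized Fermi sea} $\omega_{P,\xi}$ is the Slater state whose occupied space is $\operatorname{ran}P\otimes\xi$.
\end{definition}

\subsection{From open gaps to ferromagnets}
For $U=0$ and irrational $\alpha$, the list of insulating phases is now complete. Avila and Jitomirskaya proved that $\Sigma$ is a Cantor set \cite{AJ}. After the noncritical case was settled by Avila--You--Zhou \cite{AYZ}, Borgnia and Faust showed that every labeled gap is open at critical coupling too \cite{BF}. Thus the density, as a function of $\mu$, has a plateau at each point of $2(\Z+\alpha\Z)\cap(0,2)$ and at no other point of $(0,2)$. All these plateaus are unpolarized.

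The next question is what happens when the electrons interact. Marcelli, Miyao, Monaco, Teufel and Wesle proved that the gapped phases persist under weak interactions, with the same Hall conductivity \cite{MMMTW}. The allowed interaction strength depends on the gap. This leaves open whether infinitely many plateaus exist at one fixed $U$, and whether the interaction creates new ones.

New plateaus are expected to come from quantum Hall ferromagnetism \cite{SKKR}, which has been seen numerically in \eqref{eq:hubbard} \cite{Palm,Mai}. Deriving ferromagnetism from the Hubbard interaction is an old problem \cite{LiebSurvey}. The classical theorems need a single hole and $U=\infty$ \cite{Nagaoka}, or specially built hopping matrices with flat or nearly flat bands \cite{Lieb,Mielke,Tasaki92,Tasaki03}. Tasaki's treatment of nearly flat bands uses a basis of localized orbitals, which a band with nonzero Chern number lacks \cite{MPPT}. The closest result for \eqref{eq:hubbard} is due to Katsura, Maruyama, Tanaka and Tasaki \cite{KMTT}. They proved ferromagnetism on thin tori whose circumference is tuned to a rational flux so that the bands are exactly flat.

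We treat the two-dimensional model, with no restriction on the size of $U$.

\begin{theorem}[Ferromagnetism at every repulsion]
\label{thm:main}
Let $\alpha$ be irrational with
\begin{align}
 \liminf_{q\to\infty}\,q\log q\,\norm{q\alpha}=0.
 \label{eq:arith}
\end{align}
This holds for almost every $\alpha$. For every $U>0$ there are infinitely many $q$, with Fermi projectors $P_q$ and disjoint nonempty open intervals $I_q$, such that
\begin{align*}
 \tau(P_q)=\norm{q\alpha},\qquad |\Ch(P_q)|=q,
\end{align*}
and for $\mu\in I_q$ the ground states are exactly the mixtures over $\xi$ of the states $\omega_{P_q,\xi}$.
\end{theorem}

These densities have the form $|q\alpha-p|$ with $p,q$ coprime. They lie outside $2(\Z+\alpha\Z)$, so none of the plateaus is present at $U=0$. Theorem~\ref{thm:main} follows from a statement about one rational approximation.

\begin{theorem}[A ferromagnet near every rational]
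\label{thm:quant}
There is an absolute constant $C_*$ with the following property. Let $p,q$ be coprime, $q\geq1$, and suppose that
\begin{align}
 0<\Bigl|\alpha-\frac pq\Bigr|\leq\frac1{C_*q^2\log(2q+2q/U)}.
 \label{eq:window}
\end{align}
Then $H$ has a Fermi projector $P$ with $\rho=\tau(P)=|q\alpha-p|$ and $|\Ch(P)|=q$. For all $\mu$ in a nonempty open interval:
\begin{enumerate}
\item[(i)] the ground states on $\Z^2$ are exactly the mixtures of the states $\omega_{P,\xi}$;
\item[(ii)] on every torus $\Lambda_L$ with $L\alpha\in\Z$, the lowest eigenspace of $\mathbf H$ in Fock space is a single spin multiplet, with $\rho L^2$ electrons and maximal total spin $\rho L^2/2$.
\end{enumerate}
\end{theorem}

The interval does not depend on $L$, so (ii) gives a uniform charge gap. Taking $p/q=0/1$ gives the quantum Hall ferromagnet at filling factor one, for all small $\alpha>0$ and all $U\geq e^{-c/\alpha}$. The next result shows that this threshold has the right form at $\alpha=1/m$, and that Theorem~\ref{thm:main} needs irrational flux.

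\begin{theorem}[Rational flux]
\label{thm:rational}
There is an absolute constant $C$ such that, if $\alpha$ is rational with denominator $m$ and $U<C^{-m}$, then for no $\mu$ is there a ground state of positive density with all spins parallel.
\end{theorem}

The gaps we use are among those opened in \cite{BF}. We need the stronger fact that the band below each gap is exponentially narrower than the gap itself, and we prove this directly. As in \cite{BF}, the argument rests on symmetries of the two-dimensional operator.

\section{Propagating Single Occupancy}
\label{sec:manybody}
Let $P$ be the Fermi projector of a bounded gap with upper edge $E_0+\Delta$. Put
\begin{align}
 \rho=\tau(P),\qquad T=(H-E_0)P,\qquad W=\sum_{y\in\Z^2}(1+|y|)^5\,|T(0,y)|,
 \label{eq:W}
\end{align}
where $|y|$ is the graph distance to the origin. We think of $W$ as a weighted bandwidth. Schur's test gives $\norm T\leq W$.

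The arguments of this section apply both on $\Z^2$ and on $\Lambda_L$, with the same numbers $E_0,\Delta,\rho,W$. Indeed, the torus operators are the Floquet fibers at quasimomentum zero for the period lattice $(L\Z)^2$. The rank of $P$ is independent of the quasimomentum, so $\rho$ is unchanged. The kernel of $T$ is periodized, which can only decrease the sum in \eqref{eq:W}.

We work with the overcomplete family of unit vectors $w_x=\rho^{-1/2}Pe_x$, and set $K_{xy}=\kb{w_x}{w_y}$.

\begin{definition}[Centered second quantization]
For finite-rank $A$, define $\widehat A$ by linearity and
\begin{align}
 \widehat{\kb f{f'}}=\sum_\sigma c^*_\sigma(f)c_\sigma(f')-\langle f',f\rangle
 =c^*_\uparrow(f)c_\uparrow(f')-c_\downarrow(f')c^*_\downarrow(f).
 \label{eq:hat}
\end{align}
For a state $\omega$, define the seminorm $\norm A_\omega=\omega(\widehat A^{\,*}\widehat A)^{1/2}$.
\end{definition}

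Formula \eqref{eq:hat} gives $\norm{\widehat K_{xy}}\leq2$. The map $A\mapsto\widehat A$ preserves commutators, so
\begin{align}
 \norm{[A,B]}_\omega\leq\norm{\widehat A}\,\norm B_\omega+\norm{\widehat B}\,\norm A_\omega.
 \label{eq:comm}
\end{align}
For a unit vector $f$, the operator $\widehat{\kb ff}$ is the occupation of $f$ minus one. Its eigenvalues are $0,\pm1$, so its absolute value equals its square. By scaling,
\begin{align}
 \bigl|\omega\bigl(\widehat{\kb ff}\bigr)\bigr|\leq\bigl\lVert\kb ff\bigr\rVert_\omega^2
 \qquad\text{whenever }\norm f\geq1.
 \label{eq:square}
\end{align}

Fix an invariant state $\omega$. Let $\kappa_0$ and $\kappa_2$ be the probabilities that $w_x$ is empty and doubly occupied. They do not depend on $x$, and
\begin{align}
 \omega(\widehat K_{xx})=\kappa_2-\kappa_0,\qquad \norm{K_{xx}}_\omega^2=\kappa_0+\kappa_2.
\end{align}
The next lemma bounds every hopping expectation inside the band by the first power of these probabilities.

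\begin{lemma}[Propagation]
\label{lem:propagation}
There is an absolute constant $C_0\geq1$ such that, if $W\leq1$, then
\begin{align}
 \norm{K_{xy}}_\omega^2+|\omega(\widehat K_{xy})|\leq C_0(1+|x-y|)^5(\kappa_0+\kappa_2)
 \qquad\text{for all }x,y.
\end{align}
\end{lemma}

\begin{proof}
As in \cite{KMTT}, the band energy forces neighboring orbitals to overlap. On $\Z^2$ the spectrum is symmetric and $\tau(H^2)=4$, so $E_0\leq-2$. Hence $\tau(HP)\leq(E_0+W)\rho\leq-\rho$. By \eqref{eq:turn}, $\tau(HP)=-4\operatorname{Re}\tau(S_jP)$ for $j=1,2$. Thus $s=\langle w_x,w_y\rangle$ satisfies $|s|\geq1/4$ whenever $|x-y|=1$.

Let $M(m)=\sup_{|x-y|\leq m}\norm{K_{xy}}_\omega$. For neighbors $x,y$, direct multiplication gives
\begin{align*}
 2sK_{xy}=[K_{xx},K_{yy}]+[K_{xx},[K_{xx},K_{yy}]]+2|s|^2K_{xx}.
\end{align*}
By \eqref{eq:comm}, the three terms have seminorms at most $2M(0)$, $4M(0)$ and $2M(0)$. Therefore $M(1)\leq16M(0)$.

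If $|x-y|\leq2m$, choose $z$ within distance $m$ of both points. The identity
\begin{align*}
 K_{xy}=[K_{xz},K_{zy}]+\langle w_y,w_x\rangle K_{zz}
\end{align*}
and \eqref{eq:comm} give $M(2m)\leq5M(m)$. Since $5<2^{5/2}$, we obtain $M(m)\leq80(1+m)^{5/2}M(0)$.

Finally, put $f_k=2w_x+\ii^kw_y$ for $k=0,1,2,3$. Then
\begin{align*}
 K_{xy}=\frac18\sum_k\ii^k\kb{f_k}{f_k},\qquad \norm{f_k}\geq1,\qquad
 \bigl\lVert\kb{f_k}{f_k}\bigr\rVert_\omega\leq9M(|x-y|).
\end{align*}
By \eqref{eq:square}, $|\omega(\widehat K_{xy})|\leq\frac{81}2M(|x-y|)^2$. This proves the lemma, because $M(0)^2=\kappa_0+\kappa_2$.
\end{proof}

For an exactly flat band of uniform density, it is familiar that the projected interaction is a sum of squares of local charge or spin operators; see, for example, \cite{TPTH}. Lemma~\ref{lem:propagation} lets these squares absorb the dispersion of the band.

\begin{theorem}[Criterion for ferromagnetism]
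\label{thm:criterion}
Let $g=\min\{U,\Delta/2\}$. If
\begin{align}
 C_0W<\mu-E_0<\rho g/6,
 \label{eq:criterion}
\end{align}
then conclusions \textup{(i)} and \textup{(ii)} of Theorem~\ref{thm:quant} hold for $P$.
\end{theorem}

\begin{proof}
Since $\Delta\leq8$, condition \eqref{eq:criterion} implies $W\leq1$. Let $\omega$ be invariant, and put
\begin{align*}
 \mu'=\mu-E_0,\qquad d=\omega(n_{0\uparrow}n_{0\downarrow}),\qquad n_\perp=\tau(P^\perp\gamma P^\perp).
\end{align*}
A polarized Fermi sea has energy $\mathfrak e_P=\tau((H-\mu)P)$. By cyclicity of the trace,
\begin{align}
 \mathfrak e(\omega)-\mathfrak e_P
 =\tau\bigl(T(\gamma-P)\bigr)-\mu'\tau\bigl(P(\gamma-P)\bigr)+\tau\bigl((H-\mu)P^\perp\gamma\bigr)+Ud.
 \label{eq:excess}
\end{align}
The $(y,0)$ entry of $P(\gamma-P)P$ equals $\rho\,\omega(\widehat K_{0y})$. Hence the first term is at least $-C_0W\rho(\kappa_0+\kappa_2)$ by Lemma~\ref{lem:propagation}, and the second equals $\mu'\rho(\kappa_0-\kappa_2)$. The third is at least $(\Delta-\mu')n_\perp$.

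For the last term, write $c_{0\sigma}=b_\sigma+r_\sigma$ with $b_\sigma=c_\sigma(Pe_0)$ and $r_\sigma=c_\sigma(P^\perp e_0)$. Then
\begin{align*}
 b_\downarrow b_\uparrow=c_{0\downarrow}c_{0\uparrow}+b_\uparrow r_\downarrow-c_{0\downarrow}r_\uparrow .
\end{align*}
Apply this to the cyclic vector $\Psi$ of $\omega$. As $\sum_\sigma\norm{r_\sigma\Psi}^2=n_\perp$, we get $\rho^2\kappa_2\leq3(d+n_\perp)$. So $Ud\geq g\rho^2\kappa_2/3-gn_\perp$, and \eqref{eq:excess} becomes
\begin{align*}
 \mathfrak e(\omega)-\mathfrak e_P\geq
 \rho(\mu'-C_0W)\kappa_0+\rho\Bigl(\frac{\rho g}3-\mu'-C_0W\Bigr)\kappa_2+(\Delta-\mu'-g)n_\perp .
\end{align*}
All three coefficients are positive. Thus the minimum energy is $\mathfrak e_P$, and every minimizer has $\kappa_0=\kappa_2=n_\perp=0$.

Consider such a minimizer. By invariance, $c_\sigma(f)\Psi=0$ for all $f\perp\operatorname{ran}P$. The $w_x$ span a dense subspace of $\operatorname{ran}P$, so Lemma~\ref{lem:propagation} gives $\widehat{\kb f{f'}}\Psi=0$ for all $f,f'\in\operatorname{ran}P$. Choose an orthonormal basis $(f_i)$ of this range. Taking $f=f'=f_i$ shows that each $f_i$ holds exactly one electron. Hence $\omega$ is determined by a state of the corresponding spins.

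For $i\neq j$, the operator $\widehat{\kb{f_i}{f_j}}$ kills the triplet states of these two spins and maps the singlet to a vector of norm $\sqrt2$. So every pair is a triplet, and the spin state is permutation invariant. On $\Z^2$ there are infinitely many spins. By St\o rmer's theorem \cite{Stormer}, a permutation-invariant state is then a mixture of product states $\varrho^{\otimes\infty}$. Zero singlet weight forces $\operatorname{tr}\varrho^2=1$ almost surely. This proves (i).

On the torus, the same conditions say that $\omega$ is supported on the multiplet of spin $\rho L^2/2$ built from $\operatorname{ran}P$. Averaging any lowest eigenstate of $\mathbf H$ over the finite group generated by the magnetic translations gives an invariant minimizer. Its support contains the original eigenvector. This proves (ii).
\end{proof}

\section{Proof of Main Result}
\label{sec:main}
To apply Theorem~\ref{thm:criterion} at a fixed flux, we need a sequence of increasingly flat bands at the bottom of $\Sigma$.

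\subsection{Flat subbands}
\begin{theorem}[Flatness]
\label{thm:flat}
There are absolute constants $c_1,C_1>0$ with the following property. Let $p,q$ be coprime, $q\geq1$, and suppose that
\begin{align}
 \beta:=|q\alpha-p|>0,\qquad a:=\frac1{q\beta}\geq C_1\log(2q).
 \label{eq:a}
\end{align}
Then $H$ has a bounded gap whose Fermi projector satisfies
\begin{align}
 \tau(P)=\beta,\qquad |\Ch(P)|=q,\qquad W\leq e^{-c_1a}\Delta.
\end{align}
\end{theorem}

The proof is in Section~\ref{sec:flat}. For fixed $p/q$ and $\beta\to0$, these Landau subbands are known from semiclassical analysis \cite{HS,RB}; see also \cite{HSR}. What matters here is uniformity in $q$. For a typical $\alpha$, the largest values of $a$ exceed $\log q$ only slightly, so the exponent must be linear in $a$ with an absolute constant.

\subsection{Choosing the flux}
\begin{proof}[Proof of Theorem~\ref{thm:quant}]
Condition \eqref{eq:window} says that $a\geq C_*\log(2q+2q/U)$, so Theorem~\ref{thm:flat} applies if $C_*\geq C_1$. Since $g\geq\frac18\Delta\min\{U,1\}$, the interval \eqref{eq:criterion} is nonempty once
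\begin{align*}
 48\,C_0\,qa\,e^{-c_1a}<\min\{U,1\}.
\end{align*}
We have $q/\min\{U,1\}\leq e^{a/C_*}$ and $a\geq C_*\log2$, so this holds for a large absolute $C_*$. Now apply Theorem~\ref{thm:criterion}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By \eqref{eq:arith}, infinitely many fractions $p/q$ satisfy \eqref{eq:window}. Passing to lowest terms preserves that inequality, and infinitely many fractions remain because $\alpha$ is irrational. Apply Theorem~\ref{thm:quant} to each. Their densities are distinct, so their intervals of chemical potential are disjoint. Finally, $\sum1/(q\log q\log\log q)$ diverges, so Khinchin's theorem \cite[Theorem~32]{Khinchin} gives \eqref{eq:arith} for almost every $\alpha$.
\end{proof}

\subsection{Rational flux}
\begin{proof}[Proof of Theorem~\ref{thm:rational}]
By Chambers' formula \cite{Chambers}, the $m\times m$ Bloch matrices of $H$ have characteristic polynomials $\mathcal D(E)\pm2\cos(mk_1)\pm2\cos(mk_2)$, where $\mathcal D$ does not depend on $k$. In particular $|\mathcal D(E_0)|=4$. The roots of the monic polynomial $\mathcal D$ lie in $[-4,4]$, so $|\mathcal D'|\leq m8^m$ there. If a Bloch matrix has an eigenvalue in $[E_0,\mu]$, then
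\begin{align*}
 2|\cos(mk_1)|+2|\cos(mk_2)|\geq4-m8^m(\mu-E_0).
\end{align*}
Such $k$ form a set of measure $O(m8^m(\mu-E_0))$. Hence $N(\mu)\leq C^m(\mu-E_0)$ for $\mu\geq E_0$.

Suppose that a ground state of positive density has all spins up. Since $N(E_0)=0$, comparison with the vacuum gives $\mu>E_0$. The state has $\gamma\leq1$, so its energy is at least that of the up-spin Fermi sea filled to $\mu$. Add to that sea a down-spin sea filled to $E_0+t$, with $t>0$. The energy per site changes by at most
\begin{align*}
 N(E_0+t)\bigl(E_0+t-\mu+UN(\mu)\bigr).
\end{align*}
This must be nonnegative, and $N(E_0+t)>0$. Letting $t\to0$ gives $\mu-E_0\leq UN(\mu)$, and so $U\geq C^{-m}$.
\end{proof}

\section{Proof of Flatness}
\label{sec:flat}
Complex conjugation reverses the flux, so we may assume $q\alpha-p=\beta$. Put
\begin{align}
 Q=1/\beta=qa,\qquad \varphi_n=q\theta+n\beta .
\end{align}
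On the fiber at $\theta$, the operator $S_2^q$ multiplies by $e^{2\pi\ii\varphi_n}$. We call $\varphi_n$ the \emph{slow phase}; it increases by one over a period of $Q$ sites.

We first show that a state of low energy can hardly change its complex argument over $q$ sites. Duality turns this into a potential that confines the slow phase near $\Z$. The potential produces exponential barriers and allows at most one low state per period. A second use of duality shows that these states all have nearly the same energy.

Constants $c,C>0$ are absolute unless they carry subscripts, and all estimates are uniform in $\theta$. We choose $C_1$ in \eqref{eq:a} last. In particular, any fixed power of $Q$ can be absorbed into any fixed exponential $e^{ca}$.

\subsection{Solutions at the bottom of the spectrum}
Write $h_J$ for the Dirichlet restriction of $h_\theta$ to an interval $J$ of sites. For $i<l$ and $E\leq E_0$, set
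\begin{align}
 D^E_\theta(i,l)=\det\bigl(h_{\{i+1,\dots,l-1\}}-E\bigr),\qquad D=D^{E_0},
\end{align}
where the empty determinant is one. We often omit $\theta$. This determinant is the value at $l$ of the solution of $h_\theta\psi=E\psi$ with $\psi_i=0$ and $\psi_{i+1}=1$. Since $h_\theta-E_0\geq0$ has no finitely supported null vector, $D^E\geq D>0$.

We recall two standard formulas. The first is the ground-state representation; see \cite{FSW}. Given a finitely supported $f$, take the positive solution $\psi=D(n_0,\cdot)$ with $n_0$ far to the left. Put $F_n=f_n/\psi_n$ and $r_n=1/(\psi_n\psi_{n+1})$. Summation by parts and constancy of the Wronskian give
\begin{align}
 \EE(f):=\langle f,(h_\theta-E_0)f\rangle=\sum_n\frac{|F_{n+1}-F_n|^2}{r_n},\qquad
 D(i,l)=\psi_i\psi_l\sum_{n=i}^{l-1}r_n .
 \label{eq:gsr}
\end{align}

For the second, let $J$ be finite and $E\leq E_0$, or let $J=\Z$ and $E<E_0$. The Green function $G=(h_J-E)^{-1}$ has positive entries, because the off-diagonal entries of $h_J$ are nonpositive and connect all sites. It is built from solutions $u,v$ that are positive on $J$ and have Wronskian one. With $t_n=u_n/v_n$,
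\begin{align}
 G(n,m)&=u_nv_m &&(n\leq m),\notag\\
 D^E(n,m)&=u_mv_n-u_nv_m=G(n,m)\,(t_m/t_n-1) &&(n<m).
 \label{eq:green}
\end{align}
In particular, $t_n$ is increasing.

All energies below are measured in units of $1/\Gamma$, where
\begin{align}
 \Gamma=q\int_0^1D_\theta(0,q)\dd\theta .
\end{align}
We never need to know the size of $\Gamma$.

\begin{lemma}[Averaging]
\label{lem:average}
For every $j\in\Z$,
\begin{align}
 \frac\Gamma2\leq\sum_{n=j}^{j+q-1}D(n,n+q)\leq2\Gamma .
\end{align}
\end{lemma}

\begin{proof}
The function $d(\theta)=D_\theta(0,q)$ is a positive trigonometric polynomial of degree $q-1$. Its Fourier coefficients therefore have modulus at most its mean $\Gamma/q$. Also $D_\theta(n,n+q)=d(\theta+n\alpha)$. For $0<|k|<q$ we have $\norm{k\alpha}\geq\norm{kp/q}-\beta\geq\frac12\norm{kp/q}$, so
\begin{align*}
 \Bigl|\sum_{n=j}^{j+q-1}e^{2\pi\ii kn\alpha}\Bigr|
 =\frac{|\sin\pi k\beta|}{|\sin\pi k\alpha|}\leq\frac{\pi}{a\norm{kp/q}} .
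\end{align*}
The sum of the right side over these $k$ is at most $Cq\log(2q)/a\leq q/2$. Hence the nonzero modes contribute at most $\Gamma/2$ in absolute value, while the zero mode contributes $\Gamma$.
\end{proof}

\subsection{Confinement from duality}
\begin{lemma}[Dual potential]
\label{lem:dual}
For every real $s$, the operator inequality
\begin{align}
 \Gamma(h_\theta-E_0)\geq2\sin(2\pi s)\sin\bigl(2\pi(\varphi_n-s)\bigr)
 \label{eq:dual}
\end{align}
holds, where the right side acts by multiplication. Let $0<\eta\leq1/10$ and $k\in\Z$. If the slow phases of $J$ lie in $k+[\eta,1-\eta]$ and differ by at most $2/5$, then
\begin{align}
 h_J-E_0\geq\eta^2/\Gamma .
 \label{eq:confine}
\end{align}
\end{lemma}

\begin{proof}
For finitely supported $f$, put $z_n=\overline{f_n}f_{n+q}$. The arithmetic--geometric mean inequality, Cauchy--Schwarz and \eqref{eq:gsr} give
\begin{align*}
 2(|z_n|-\operatorname{Re}z_n)\leq\psi_n\psi_{n+q}|F_{n+q}-F_n|^2
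 \leq D(n,n+q)\sum_{m=n}^{n+q-1}\frac{|F_{m+1}-F_m|^2}{r_m}.
\end{align*}
Each $m$ occurs for $q$ consecutive values of $n$. By Lemma~\ref{lem:average}, $\sum_n(|z_n|-\operatorname{Re}z_n)\leq\Gamma\EE(f)$. Since $\sum_nz_n=\langle f,S_1^qf\rangle$ and the fiber was arbitrary,
\begin{align*}
 \operatorname{Re}\bigl((e^{-4\pi\ii s}-1)S_1^q\bigr)\leq\Gamma(H-E_0)\qquad\text{on }\ell^2(\Z^2).
\end{align*}
Conjugation by $\mathcal R$ replaces $S_1$ by $S_2$ and fixes the right side. On a fiber, the left side becomes $\cos(2\pi(\varphi_n-2s))-\cos(2\pi\varphi_n)$. This proves \eqref{eq:dual} for almost every $\theta$, and for all $\theta$ by continuity.

For \eqref{eq:confine}, let $k+\varphi_*$ be the smallest slow phase of $J$, and take $s=\min\{\varphi_*,\frac12\}-\frac\eta2$. Then $s$ and $\varphi_n-k-s$ lie in $[\frac\eta2,\frac12-\frac\eta2]$ for $n\in J$. The right side of \eqref{eq:dual} is therefore at least $2\sin^2(\pi\eta)\geq\eta^2$ on $J$.
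\end{proof}

\begin{lemma}[Barriers]
\label{lem:barrier}
For $0<\varepsilon\leq1/20$ there is $c_\varepsilon>0$ such that, if $C_1$ is large enough in terms of $\varepsilon$, every interval of at least $\varepsilon Q$ sites contains $i<l$ with
\begin{align}
 D(i,l)\geq\Gamma e^{c_\varepsilon a}.
\end{align}
\end{lemma}

\begin{proof}
Choose a subinterval $J$ of $\lceil\varepsilon Q/5\rceil$ sites whose slow phases stay at distance at least $\varepsilon/5$ from $\Z$. By \eqref{eq:confine}, $G=(h_J-E_0)^{-1}$ has norm at most $25\Gamma/\varepsilon^2$.

Take a block $[j,j+2q]\subset J$, and put $\lambda=t_{j+2q}/t_j$. For $n,m$ in the block, \eqref{eq:green} gives
\begin{align*}
 \lambda^{-1/2}\sqrt{G(n,n)G(m,m)}\leq G(n,m)\leq\sqrt{G(n,n)G(m,m)} .
\end{align*}
Testing $G$ on the vector with entries $\sqrt{G(n,n)}$ in the block shows that $\sum_{n=j}^{j+2q}G(n,n)\leq\lambda^{1/2}\norm G$. By Lemma~\ref{lem:average} and \eqref{eq:green},
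\begin{align*}
 \frac\Gamma2\leq(\lambda-1)\sum_{n=j}^{j+q-1}G(n,n+q)\leq(\lambda-1)\lambda^{1/2}\,\frac{25\Gamma}{\varepsilon^2}.
\end{align*}
The factor $\Gamma$ cancels, and $\lambda\geq1+c\varepsilon^2$ on every block.

By Lemma~\ref{lem:average}, there is an $n$ among the first $q$ sites of $J$ with $D(n,n+q)\geq\Gamma/(2q)$. Likewise, there is an $m$ with $m+q$ among the last $q$ sites and $D(m,m+q)\geq\Gamma/(2q)$. At least $c\varepsilon a$ consecutive blocks fit between $n+q$ and $m$. Hence $t_m/t_{n+q}\geq e^{c\varepsilon^3a}\geq2$, and \eqref{eq:green} gives
\begin{align*}
 D(n+q,m)\,D(n,m+q)&\geq\tfrac14\,u_mv_{n+q}\,u_{m+q}v_n
 =\frac{t_m}{4t_{n+q}}\,(u_{n+q}v_n)(u_{m+q}v_m)\\
 &\geq\frac{t_m}{4t_{n+q}}\,D(n,n+q)\,D(m,m+q)
 \geq\frac{\Gamma^2e^{c\varepsilon^3a}}{16q^2}.
\end{align*}
After absorbing $16q^2$, one of the two factors on the left has the required size.
\end{proof}

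\begin{lemma}[One low state per period]
\label{lem:count}
With $\delta_1=Q^{-4}/\Gamma$, we have $N(E_0+\delta_1)\leq\beta$.
\end{lemma}

\begin{proof}
For each integer $k$, delete one site whose slow phase is nearest to $k$. Each remaining component has slow phases in some $k+[\beta/2,1-\beta/2]$. Let $f$ be a unit vector supported in one component. We claim that $\EE(f)\geq2\delta_1$.

Apply Lemma~\ref{lem:barrier} with $\varepsilon=1/20$ to the sites with slow phases in $k+[0.33,0.39]$, and again to those in $k+[0.61,0.67]$. For each resulting pair $i<l$, put $R=\sum_{n=i}^{l-1}r_n$ and choose $j\in[i,l)$ with $r_j\geq R/Q$. For $n\in\{j,j+1\}$, \eqref{eq:gsr} gives
\begin{align*}
 |F_n|\leq\min\{|F_i|,|F_l|\}+\sqrt{R\,\EE(f)},\qquad\text{so}\qquad
 \frac{|F_n|^2}{r_j}\leq2Q\Bigl(\frac1{D(i,l)}+\EE(f)\Bigr).
\end{align*}
Cutting $f$ at the bond $(j,j+1)$ raises the total energy of the pieces by at most $(|F_j|^2+|F_{j+1}|^2)/r_j$. The two cuts give three pieces, and \eqref{eq:confine} applies to each with $\eta=\beta/2$. Thus
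\begin{align*}
 \frac1{4Q^2\Gamma}\leq\EE(f)+8Q\Bigl(\frac{e^{-ca}}\Gamma+\EE(f)\Bigr).
\end{align*}
It follows that $\EE(f)\geq1/(72Q^3\Gamma)\geq2\delta_1$.

Different components do not interact. By the min--max principle, a box of $m$ sites has at most $\beta m+2$ eigenvalues below $E_0+2\delta_1$. The normalized eigenvalue counting measures, averaged over $\theta$, converge weakly to $\nu$ as $m\to\infty$. This proves the lemma.
\end{proof}

\subsection{The low states form one narrow band}
Let $0<\varepsilon\leq1/20$, to be fixed shortly, and put $\delta_0=e^{-c_\varepsilon a}/\Gamma$.

\begin{lemma}[Locality]
\label{lem:local}
For $f\in C_c^\infty(\mathbb R)$, $\delta\geq\delta_0$, $k\geq0$ and $j=1,2$,
\begin{align}
 \bigl\lVert\partial_j^kf\bigl((H-E_0)/\delta\bigr)\bigr\rVert\leq C_{f,k}(\varepsilon Q)^k .
\end{align}
The constant does not depend on $\varepsilon$.
\end{lemma}

\begin{proof}
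Use \eqref{eq:green} with $J=\Z$ and $E=E_0-\delta$, so that $0\leq G\leq1/\delta$. A pair from Lemma~\ref{lem:barrier} has $D^E(i,l)\geq1/\delta\geq G(i,l)$. Hence $t_n$ at least doubles across every interval of $\ell=\lceil\varepsilon Q\rceil$ sites. The inequality $\delta\norm{Ge_n}^2\leq G(n,n)$ gives
\begin{align*}
 \delta\sum_{m\leq n}u_m^2\leq t_n,\qquad \delta\sum_{m\geq n}v_m^2\leq1/t_n .
\end{align*}
Therefore $B=\delta G$ satisfies $\norm{\mathbf 1_{(-\infty,n]}B\mathbf 1_{[m,\infty)}}\leq(t_n/t_m)^{1/2}$ for $n\leq m$.

Split $\Z$ into blocks of length $\ell$. The part of $B$ joining blocks whose indices differ by $s$ has norm at most $C2^{-|s|/2}$. On that part, $\partial_1$ costs a factor at most $(|s|+1)\ell$. Summing over $s$ gives $\norm{\partial_1^kB}\leq C_k\ell^k$.

Write $f((h_\theta-E_0)/\delta)=\Phi(B)$, where $\Phi\in C_c^\infty(\mathbb R)$ agrees with $f(1/b-1)$ for $0<b\leq1$. Duhamel's formula gives $\norm{\partial_1^ke^{\ii sB}}\leq C_k(1+|s|)^k\ell^k$. Fourier inversion for $\Phi$ then proves the claim for $j=1$. The case $j=2$ follows from \eqref{eq:turn}.
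\end{proof}

Locality in both directions prevents any part of the spectrum from carrying much less than one state per period.

\begin{lemma}[Minimal mass]
\label{lem:mass}
There is an absolute $\varepsilon_0>0$ such that, if $A$ is a real smooth function of $H$ with $\norm A=1$ and $\norm{\partial_jA}\leq\varepsilon_0Q$ for $j=1,2$, then $\tau(A^2)\geq2\beta/3$.
\end{lemma}

\begin{proof}
Choose $\theta_1$ where the fiber has norm $\norm{A_{\theta_1}}=1$. Let $m=\lfloor Q/2\rfloor$, and average the block-diagonal part of $A_{\theta_1}$ over the $m$ partitions of $\Z$ into intervals of $m$ sites. With $\mathcal F_m$ the Fej\'er kernel, the result is
\begin{align*}
 \int_{-1/2}^{1/2}e^{2\pi\ii sX_1}A_{\theta_1}e^{-2\pi\ii sX_1}\mathcal F_m(s)\dd s .
\end{align*}
Its distance from $A_{\theta_1}$ is at most $\int\min\{2,2\pi|s|\varepsilon_0Q\}\mathcal F_m(s)\dd s\leq C\sqrt{\varepsilon_0}$. For small $\varepsilon_0$, some interval $J$ of $m$ sites therefore has $\norm{A_{\theta_1}\mathbf 1_J}\geq0.9$. Since $\norm{\partial_\theta A_\theta}\leq2\pi\norm{\partial_2A}$, it follows that
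\begin{align}
 \sum_{n\in J}\norm{A_{\theta+n\alpha}e_0}^2=\sum_{n\in J}\norm{A_\theta e_n}^2
 \geq(0.9-\pi\varepsilon_0)^2\geq\frac23\qquad\text{for }|\theta-\theta_1|<\beta/2 .
 \label{eq:mass}
\end{align}

For $0<n\leq Q/2$ we have $n\alpha=np/q+n\beta/q$ with $n\beta/q\leq1/(2q)$. Treating $q\mid n$ and $q\nmid n$ separately gives $\norm{n\alpha}\geq\beta$. So the arcs of length $\beta$ centered at $\theta_1+n\alpha$, $n\in J$, are disjoint. Now integrate \eqref{eq:mass} and use $\tau(A^2)=\int_0^1\norm{A_\theta e_0}^2\dd\theta$.
\end{proof}

\begin{proof}[Completion of the proof of Theorem~\ref{thm:flat}]
Fix smooth functions $f_0,f_1$ with values in $[0,1]$. Let $f_0$ be supported in $(-1,2)$ and equal one on $[0,1]$. Let $f_1$ be supported in $(1/2,2)$ with $f_1(1)=1$. Fix an absolute $\varepsilon$ so small that, for both functions, the bound in Lemma~\ref{lem:local} with $k=1$ is at most $\min\{\varepsilon_0,1/10\}Q$. Then take $C_1$ large. In particular, $8\delta_0<\delta_1$.

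Lemma~\ref{lem:mass}, applied to $f_0((H-E_0)/\delta_0)$, gives $\nu([E_0,E_0+2\delta_0))\geq2\beta/3$. Suppose that $E_0+\delta\in\Sigma$ for some $\delta\in[4\delta_0,\delta_1/2]$. The same lemma, applied to $f_1((H-E_0)/\delta)$, gives mass at least $2\beta/3$ to the disjoint interval $(E_0+\delta/2,E_0+2\delta)$. This contradicts Lemma~\ref{lem:count}. Hence
\begin{align}
 \Sigma\cap[E_0+4\delta_0,\,E_0+\delta_1/2]=\emptyset .
\end{align}
The Fermi projector of this gap is $P=f_0((H-E_0)/(4\delta_0))$. It has $0<\rho\leq\beta<1$, so the gap is bounded, and $\Delta\geq\delta_1/2$.

By Theorem~\ref{thm:label}, $\rho=n\alpha+m$ with $n=\Ch(P)$ and $m\in\Z$. Our choice of $\varepsilon$ gives
\begin{align*}
 |n|\leq4\pi\rho\,\norm{\partial_1P}\,\norm{\partial_2P}<Q/2 .
\end{align*}
The integer $np+mq=q\rho-n\beta$ thus has modulus less than $1/a+1/2<1$, so it vanishes. Since $p,q$ are coprime, $q$ divides $n$, and $\rho=(n/q)\beta$. From $0<\rho\leq\beta$ we conclude that $n=q$ and $\rho=\beta$.

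Finally, $T=4\delta_0f_2((H-E_0)/(4\delta_0))$ with $f_2(s)=sf_0(s)$. Since $X_je_0=0$, Lemma~\ref{lem:local} gives $\norm{X_j^7Te_0}=\norm{(\partial_j^7T)e_0}\leq C\delta_0Q^7$. By Cauchy--Schwarz,
\begin{align*}
 W\leq C\,\norm{(1+|X_1|+|X_2|)^7Te_0}\leq C\delta_0Q^7\leq CQ^{11}e^{-c_\varepsilon a}\Delta\leq e^{-c_\varepsilon a/2}\Delta .
\end{align*}
This proves the theorem with $c_1=c_\varepsilon/2$.
\end{proof}

\paragraph{Scope}
The ferromagnetic phases above accumulate at zero density, and we do not determine the phases between them. We also do not treat irrational fluxes that fail \eqref{eq:arith}, such as the golden mean. Whether every irrational flux gives ferromagnetism at arbitrarily weak repulsion is left open.

\begingroup
\raggedright
\endgroup
\end{document}
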